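# Common zeros of Legendre polynomials and a 2-adic form of Littlewood's factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Stieltjes's conjecture that Legendre polynomials of different degrees have no common zero other than $0$. We also prove Veselov's conjecture on Hermite Wronskians for all hooks, and for all partitions whose character degree is not divisible by $8$. Both proofs sort the zeros 2-adically, the first by a Newton polygon and the second by the 2-core tower, and then compare a zero with a conjugate at or near its negative.

## 1. Introduction

Let $P_n$ be the Legendre polynomials, and let $He_n$ be the Hermite polynomials, defined by $\sum He_n(x)t^n/n!=e^{xt-t^2/2}$. For a partition $\lambda$ with $\beta$-numbers $\beta_1,\dots,\beta_k$, let $H_\lambda$ be the Wronskian of $He_{\beta_1},\dots,He_{\beta_k}$, made monic. Parity forces coincidences at the origin: every $P_{2n+1}$ vanishes there, and $H_\lambda$ can vanish there to high order. Two conjectures say that there are no others.

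Stieltjes [St] conjectured in 1890 that $P_m$ and $P_n$ have no common nonzero root when $m\ne n$. This would follow from his conjecture that $P_{2n}$ and $P_{2n+1}/x$ are irreducible, which is known for special families of degrees; see [W] and [CH]. The question arises in the study of nodal sets on the sphere [BR]. The best general result we know of is that of Mangoubi and Weller Kadets [MW]: the number of $n\le N$ for which $P_n$ vanishes at a given nonzero point is subpolynomial in $N$.

Veselov conjectured that the nonzero roots of $H_\lambda$ are simple [FHV]. This is known for rectangles [Du], for partitions with two rows, and for some further families where an irreducibility theorem is available [GG].

For $H_\lambda$, our starting point is the factorization of a Schur function at $(X,-X)$ into two Schur functions of $X^2$. It is due to Littlewood [Li], and Lübeck and Prasad [LP] use it to relate characters of symmetric and hyperoctahedral groups. The 2-core appearing in it accounts for the zero of $H_\lambda$ at the origin, as shown by Bonneux, Dunning and Stevens [BDS]. We show that over the 2-adic numbers the factorization can be iterated, and that it then accounts for all the zeros. There are two steps.

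1. The zeros fall into *levels*, indexed by the rows of the 2-core tower. A box in row $j$ accounts for $2^j$ zeros, and zeros of high level have many conjugates over $\mathbb Q_2$.
2. A coincidence at one zero is repeated at its conjugates. The differential equation turns this into a vanishing sum, in which the term coming from a pair $(X,-X)$ is 2-adically larger than all the others.

The main result, Theorem 6.1, is Stieltjes's conjecture on common zeros. There the first step is a Newton polygon computation, which resembles the one-row case above. That computation is elementary and goes back to Wahab [W], so the new part is the second step.

Theorem 6.2 uses the first step for arbitrary partitions. It shows that a multiple nonzero root of $H_\lambda$ requires at least four boxes in one row of the tower. A consequence is the analogue of Stieltjes's conjecture for Laguerre polynomials with parameter $\frac12,\frac32,\dots$. We do not prove Veselov's conjecture for all partitions, nor the irreducibility conjecture.

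## 2. The core tower

We fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_2$, and write $v$ for the valuation with $v(2)=1$. Let $\sigma(k)$ be the sum of the binary digits of $k$. Then $v(k!)=k-\sigma(k)$ and $v\binom{2k}{k}=\sigma(k)$.

The $\beta$-numbers of $\lambda=(\lambda_1\ge\dots\ge\lambda_k\ge0)$ are the numbers $\lambda_a+k-a$. Separate them by parity, halve them and round down. This gives the $\beta$-numbers of two partitions $\lambda^0,\lambda^1$, the 2-quotient of $\lambda$. When the order of this pair matters, we take $k$ even.

The 2-core $c(\lambda)$ is the staircase left after removing as many dominoes as possible. For fixed $k$, two partitions have the same core exactly when they have equally many even $\beta$-numbers. We have $|\lambda|=|c(\lambda)|+2|\lambda^0|+2|\lambda^1|$.

**Definition 2.1.** The row sizes of the 2-core tower are
$$N_0(\lambda)=|c(\lambda)|,\qquad N_j(\lambda)=N_{j-1}(\lambda^0)+N_{j-1}(\lambda^1)\quad(j\ge1).$$

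Thus $|\lambda|=\sum_j2^jN_j(\lambda)$. For a one-row partition $(n)$, the $N_j$ are the binary digits of $n$.

**Lemma 2.2.** *Suppose that $\lambda$ has at most two rows, or that $\lambda$ is a hook, or that the degree $f^\lambda$ of the corresponding symmetric group character is not divisible by $8$. Then $N_j(\lambda)\le3$ for all $j$.*

*Proof.* If $\lambda$ has at most $k$ rows, then $\lambda^0$ and $\lambda^1$ together have at most $k$ rows. Staircases with at most two rows in total have at most three boxes. This proves the first case.

The $\beta$-numbers of a hook are obtained from $0,1,\dots,k-1$ by replacing one of them. Its quotient therefore consists of a hook and the empty partition, or of a row and a column. The core of a hook has at most three boxes. The core of a row or column has at most one box, and its quotient is again a single row or column. This proves the second case.

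For the third, Macdonald's formula [M1] gives
$$v(f^\lambda)=\sum_jN_j-\sigma(|\lambda|)\ \ge\ \sum_j\big(N_j-\sigma(N_j)\big)=\sum_jv(N_j!).$$
The right side is at least $3$ if some $N_j\ge4$. ∎

## 3. A 2-adic form of a theorem of Littlewood

For a series $E=\sum h_nt^n$ with $h_0=1$, put
$$\mathcal S_{\lambda/\mu}[E]=\det(h_{\lambda_a-\mu_b-a+b}).$$
These are specializations of skew Schur functions, so by [M2, I.5]
$$\mathcal S_{\lambda/\mu}[EF]=\sum_\kappa \mathcal S_{\kappa/\mu}[E]\,\mathcal S_{\lambda/\kappa}[F].\tag{3.1}$$
An alphabet $(X,-X)$ corresponds to a series in $t^2$. We need the skew form of the factorization used in [LP], which is also classical.

**Proposition 3.1.** *We have $\mathcal S_{\lambda/\kappa}[F(t^2)]=0$ unless $c(\lambda)=c(\kappa)$. If the cores agree, then*
$$\mathcal S_{\lambda/\kappa}[F(t^2)]=\pm\,\mathcal S_{\lambda^0/\kappa^0}[F]\;\mathcal S_{\lambda^1/\kappa^1}[F].$$

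*Proof.* Index the rows of the determinant by the $\beta$-numbers of $\lambda$, and the columns by those of $\kappa$. An entry vanishes if its two indices have different parity, so sorting by parity leaves two diagonal blocks. The determinant is zero unless both blocks are square, which means that the cores agree. In that case the blocks are the two matrices on the right. ∎

To iterate this we use the Artin–Hasse series
$$A(t)=\exp\Big(\sum_{i\ge0}t^{2^i}/2^i\Big)\in1+t\,\mathbb Z_{(2)}[[t]].$$
For $b=(b_0,b_1,\dots)$ put
$$E_b(t)=\prod_{i\ge0}A(b_it^{2^i})=\exp\Big(\sum_{l\ge0}\frac{t^{2^l}}{2^l}\sum_{i\le l}2^ib_i^{2^{l-i}}\Big).\tag{3.2}$$
Give $b_i$ the weight $2^i$. Then $\mathcal S_{\lambda/\mu}[E_b]$ is a polynomial over $\mathbb Z_{(2)}$, homogeneous of weight $|\lambda|-|\mu|$.

**Theorem 3.2.** *Let $b_i\in\overline{\mathbb Q}_2^\times$, and suppose that the numbers $v(b_i)/2^i$ are strictly decreasing. Then for every partition $\lambda$,*
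$$v\big(\mathcal S_\lambda[E_b]\big)=\sum_iN_i(\lambda)\,v(b_i).$$

*Proof.* First regard the $b_i$ as indeterminates, and put $b'=(b_1,b_2,\dots)$. Since $E_b(t)=A(b_0t)E_{b'}(t^2)$, equation (3.1) and Proposition 3.1 give
$$\mathcal S_{\lambda/\mu}[E_b]=\sum_{c(\kappa)=c(\lambda)}\pm\, b_0^{|\kappa|-|\mu|}\,\mathcal S_{\kappa/\mu}[A]\;\mathcal S_{\lambda^0/\kappa^0}[E_{b'}]\;\mathcal S_{\lambda^1/\kappa^1}[E_{b'}].\tag{3.3}$$
We draw two conclusions.

(a) *Every monomial $\prod b_i^{m_i}$ of $\mathcal S_{\lambda/\mu}[E_b]$ satisfies*
$$M_j:=\sum_{i\ge j}2^im_i\ \le\ \sum_{i\ge j}2^iN_i(\lambda)\qquad(j\ge0).$$
For $j=0$ this follows from homogeneity. By (3.3), the case $j-1$ for $\lambda^0$ and $\lambda^1$ gives the case $j$ for $\lambda$.

(b) *The coefficient of $\prod b_i^{N_i(\lambda)}$ in $\mathcal S_\lambda[E_b]$ is a 2-adic unit.* Only $\kappa=c(\lambda)$ contributes to this coefficient in (3.3). This staircase has no hook of even length, so its Schur function involves only the odd power sums. Hence $\mathcal S_\kappa[A]=\mathcal S_\kappa[e^t]$, which is the reciprocal of a product of odd hook lengths. Since $\kappa^0$ and $\kappa^1$ are empty, (b) follows by induction on $|\lambda|$.

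Now specialize, and put $\rho_i=v(b_i)/2^i$. A monomial of weight $|\lambda|$ has valuation
$$\rho_0|\lambda|-\sum_{j\ge1}(\rho_{j-1}-\rho_j)M_j.$$
By (a), the monomial in (b) has strictly smaller valuation than every other monomial that occurs. ∎

## 4. Levels of zeros

Let $\zeta$ be a primitive eighth root of unity. For $j\ge1$, we say that $x$ has *level $j$* if
$$v(x-\zeta)=\tfrac12-2^{-j-1}.$$
The difference of two primitive eighth roots has valuation at least $\frac12$. So an equivalent condition is $v(x^4+1)=2-2^{1-j}$. In particular, the level is preserved by $x\mapsto-x$ and by conjugation over $\mathbb Q_2$.

**Theorem 4.1.** *Every nonzero root of $H_\lambda$ has a level $j\ge1$. Counted with multiplicity, exactly $2^jN_j(\lambda)$ roots have level $j$.*

*Proof.* The polynomials $h_n=He_n/n!$ satisfy $h_n'=h_{n-1}$. Hence $H_\lambda(x)$ is a constant multiple of $\mathcal S_\lambda[e^{xt-t^2/2}]$.

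Put $\iota=\zeta^2$ and $\gamma=(1-\iota)/\zeta$, so that $\gamma^2=-2$. Replacing $t$ by $\gamma t$ multiplies $\mathcal S_\lambda$ by $\gamma^{|\lambda|}$, and turns the series into
$$\frac{A(t)}{A(\iota t)}\cdot e^{\gamma(x-\zeta)t}.$$
The first factor is a splitting function of Dwork's type; compare [Pu]. By (3.2), we can write the two factors as $E_\omega$ and $E_\eta$. Suppose that $v(x-\zeta)=\frac12-d$, where $0<d<\frac12$ and $d$ is not a power of $\frac12$.

Multiplication of the series (3.2) is addition of Witt vectors. So the coordinates of $A(t)/A(Tt)$ lie in $\mathbb Z[T]$, and they vanish at $T=1$. They satisfy
$$\sum_{i\le l}2^i\omega_i(T)^{2^{l-i}}=1-T^{2^l}.$$
Differentiating at $T=1$ shows that $\omega_l(T)\equiv1-T \pmod{(1-T)^2}$. Taking $T=\iota$ gives $v(\omega_l)=\frac12$ for all $l$.

The coordinates $\epsilon_i$ of $e^t$ satisfy $\epsilon_0=1$ and $\sum_{i\le l}2^i\epsilon_i^{2^{l-i}}=0$ for $l\ge1$. Induction gives $v(\epsilon_l)=1-2^l$, because the term $i=l-1$ has strictly smaller valuation than the earlier ones. Therefore $v(\eta_l)=1-2^ld$.

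Write $E_\omega E_\eta=E_b$, and put $e_l=\min(\frac12,1-2^ld)$. The numbers $e_l/2^l$ are strictly decreasing. The difference $b_l-\omega_l-\eta_l$ is an integer polynomial of weight $2^l$ in the earlier coordinates. Its valuation is thus at least $2e_{l-1}>e_l$ for $l\ge1$, and it is zero for $l=0$. Since $v(\omega_l)\ne v(\eta_l)$, we get $v(b_l)=e_l$. Theorem 3.2 now gives
$$v(H_\lambda(x))=\text{const}+\sum_iN_i(\lambda)\min\big(\tfrac12,\,1-2^id\big).$$

As a function of $v(x-\zeta)$, the left side has slope equal to the number of roots that are closer to $\zeta$ than $x$ is. The slope changes by $2^jN_j$ at $d=2^{-j-1}$. This gives the number of roots of level $j$, and accounts for $|\lambda|-N_0$ roots in all.

Finally, apply (3.1) and Proposition 3.1 to $e^{xt}\cdot e^{-t^2/2}$. They show that $x^{N_0}$ divides $H_\lambda$. Since $\deg H_\lambda=|\lambda|$, there are no other roots. ∎

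For Legendre polynomials, write $n=2\nu+\varepsilon$ with $\varepsilon\in\{0,1\}$, and put $s=(x^2-1)/4$. Then $P_n(x)=x^\varepsilon R_n(s)$, where
$$R_n(s)={}_2F_1\big(-\nu,\nu+\varepsilon+\tfrac12;1;-4s\big)=\sum_{k=0}^{\nu}\binom\nu k\frac{(2s)^k}{k!}\prod_{i=0}^{k-1}(2\nu+2\varepsilon+1+2i).\tag{4.1}$$
The hypergeometric equation reads
$$s(1+4s)R_n''+\big(1+(6+4\varepsilon)s\big)R_n'=2\nu(2\nu+2\varepsilon+1)R_n.\tag{4.2}$$
Recall that the $N_j((\nu))$ are the binary digits of $\nu$. The next statement is Wahab's [W], written in the variable $s$.

**Proposition 4.2.** *The polynomial $R_n$ has the same Newton polygon as $\prod_j(1+2s^{2^j})^{N_j((\nu))}$. So each root has valuation $-2^{-j}$ for some $j\ge0$, and roots of equal valuation are conjugate over $\mathbb Q_2$. All roots are simple.*

*Proof.* The coefficient of $s^k$ has valuation $\sigma(k)+v\binom\nu k$. Write $\nu=\ell_1+\ell_2+\cdots$ as a sum of strictly decreasing powers of $2$.

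For $k=\ell_1+\dots+\ell_i$ the valuation is $i$, by Lucas's theorem. For $\ell_1+\dots+\ell_{i-1}<k\le\nu$ it is at least $\sigma(k)\ge i$. So the polygon has one side of length $\ell_i$ and height $1$ for each $i$. Each such side gives an irreducible factor over $\mathbb Q_2$. ∎

## 5. Conjugates of a zero

The following is the usual estimate for a ramification polygon.

**Lemma 5.1.** *Let $\alpha\ne0$ have degree $D$ over $\mathbb Q_2$, with minimal polynomial $f$, and suppose that $v(\alpha)$ has denominator $D$. Then*
$$f(\alpha(1+u))=\alpha f'(\alpha)\Big(u+\sum_{k\ge2}c_ku^k\Big),\qquad v(c_k)\ge-v(k).$$
*In particular, $v(\alpha'/\alpha-1)\le1$ for every conjugate $\alpha'\ne\alpha$.*

*Proof.* Write $f=\sum f_iX^i$. The nonzero terms of $\alpha f'(\alpha)=\sum_{i=1}^Dif_i\alpha^i$ have distinct valuations modulo $\mathbb Z$. So each has valuation at least $v(\alpha f'(\alpha))$. The coefficient of $u^k$ is
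$$\frac1k\sum_i\binom{i-1}{k-1}\,if_i\alpha^i,$$
which gives the bound. If $u\ne0$ and $v(u)>1$, the linear term has strictly smallest valuation, so $u$ is not a root. ∎

Let $\mathfrak b$ be the ideal of elements with valuation greater than $1$.

**Proposition 5.2.** *Let $s_0$ be a root of $R_n$ with $v(s_0)\ge-\frac12$. Then $R_n$ has a root $s_0(1+u_1)$ with $v(u_1)=1$. For any such $u_1$,*
$$R_n\big(s_0(1+u_1\xi)\big)=\text{const}\cdot\xi(1-\xi)\sum_{k\ge0}q_k\xi^k,$$
*where the constant is nonzero, $q_0=1$, $v(q_k)\ge k/2$ for all $k$, $v(q_3)>2$, and*
$$q_1\equiv q_2\equiv\varrho\pmod{\mathfrak b},\qquad \varrho=\frac{(2+4s_0^2)\,u_1^3}{24}.$$
*The number $\varrho$ depends only on $s_0$ and $u_1$, and $v(\varrho)\ge1$.*

*Proof.* Write
$$R_n(s_0(1+u))=s_0R_n'(s_0)\sum_{k\ge1}D_k\frac{u^k}{k!},\qquad D_0=0,\quad D_1=1.$$
By Proposition 4.2, Lemma 5.1 applies to $s_0$. A root $s_i$ which is not conjugate to $s_0$ contributes the factor $1+us_0/(s_0-s_i)$. This has integral coefficients, because $v(s_i)\ne v(s_0)$. Hence
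$$v(D_k/k!)\ge-\lfloor\log_2k\rfloor.\tag{5.1}$$

Put $z=2s_0$, so that $v(z)\ge\frac12$ and $4,\,2z,\,z^3\in\mathfrak b$. Differentiating (4.2) $k$ times gives
$$(1+2z)D_{k+2}=-\big(k+1+(4k+3+2\varepsilon)z\big)D_{k+1}+\mu_kzD_k,$$
where
$$\mu_k=\nu(2\nu+2\varepsilon+1)-2k(k-1)-(3+2\varepsilon)k\equiv\nu+k\pmod 2.$$
So the $D_k$ are integral, and modulo $\mathfrak b$ we have
$$\begin{aligned}
D_2&\equiv-(1+z),\\
D_3&\equiv(2+z)(1+z)+(\nu+1)z\equiv2+z^2+\nu z,\\
D_4&\equiv-(3+z)(2+z^2+\nu z)-\nu z(1+z)\equiv2+z^2,\\
D_5&\equiv-(4+z)(2+z^2)+(\nu+1)z(2+z^2+\nu z)\equiv0.
\end{aligned}$$
The coefficient of $u^2$ has valuation $-1$. By (5.1), the first side of the Newton polygon in $u$ joins $(1,0)$ to $(2,-1)$. This gives the root $u_1$.

Put $r_i=D_iu_1^{i-1}/i!$. Then $\sum_{i\ge1}r_i=0$, and division by $\xi(1-\xi)$ gives
$$q_k=-\sum_{i\ge k+2}r_i.$$
By (5.1), $v(r_i)\ge i-1-\lfloor\log_2i\rfloor$. This is at least $(i-2)/2$ for all $i\ge2$, so $v(q_k)\ge k/2$. It is at least $3$ for $i\ge6$.

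The congruences above give $v(r_3)\ge\frac32$ and $v(r_5)>2$. Since $u_1^3/24$ is a unit, they also give $r_4\equiv\varrho\equiv-\varrho\pmod{\mathfrak b}$. The assertions about $q_1,q_2,q_3$ follow. ∎

**Remark 5.3.** The proof shows that $u_1\equiv-2\pmod{\mathfrak b}$. So these roots of $R_n$ come in pairs close to $(s_0,-s_0)$, in addition to the exact symmetry $x\mapsto-x$.

## 6. The theorems

**Theorem 6.1.** *If $m\ne n$, then $P_m$ and $P_n$ have no common zero other than $0$.*

*Proof.* Suppose that $x_0\ne0$ is a common zero. Then $s_0=(x_0^2-1)/4$ is a common root of $R_m$ and $R_n$. By Proposition 4.2, either $-\frac12\le v(s_0)<0$ or $v(s_0)=-1$. In both cases $x_0^2=1+4s_0$ is a unit.

Let $\varepsilon$ and $\tilde\varepsilon$ be the parities of $n$ and $m$. Put $\Omega=(x^2-1)(P_mP_n'-P_nP_m')$. This vanishes at every common zero, and Legendre's equation gives
$$\Omega'=(n-m)(n+m+1)\,P_mP_n.\tag{6.1}$$
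Below, $\int_0^1$ denotes the difference of the values at $1$ and $0$ of the termwise antiderivative.

**Case 1:** $v(s_0)\ge-\frac12$.

Choose $u_1$ as in Proposition 5.2. The root $s_0(1+u_1)$ of $R_n$ has the same valuation as $s_0$, so it is conjugate to $s_0$. It is therefore also a root of $R_m$. Thus Proposition 5.2 applies to both polynomials, with the same $u_1$ and the same $\varrho$. Call the resulting polynomials $q(\xi)$ and $\tilde q(\xi)$.

Substitute
$$x=x_0\big(1+4s_0u_1\xi/x_0^2\big)^{1/2},$$
using the binomial series, so that $s=s_0(1+u_1\xi)$. We have $v\big(4^k\binom{\pm1/2}{k}\big)=\sigma(k)$ and $v(s_0u_1)\ge\frac12$. So for $k\ge1$, the coefficient of $\xi^k$ in $(x/x_0)^{\pm1}$ has valuation at least $1+k/2$. In particular these series converge on $v(\xi)\ge0$.

The function $\Omega(x(\xi))$ vanishes at $\xi=0$ and at $\xi=1$, and $dx/d\xi=2s_0u_1/x$. Hence (6.1) gives
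$$\int_0^1\xi^2(1-\xi)^2g(\xi)\,d\xi=0,\qquad g=q\,\tilde q\,(x/x_0)^{\varepsilon+\tilde\varepsilon-1}=\sum_{k\ge0} g_k\xi^k.$$
Here $g_0=1$ and $v(g_k)\ge k/2$, which justifies termwise integration. Thus
$$\sum_{k\ge0}g_kI_k=0,\qquad I_k=\frac{2}{(k+3)(k+4)(k+5)}.\tag{6.2}$$

We need better bounds for $g_1$ and $g_3$. The terms of $g_k$ that involve a nonconstant coefficient of the last factor have valuation at least $1+k/2$. The remaining part of $g_1$ is $q_1+\tilde q_1\equiv2\varrho\equiv0\pmod{\mathfrak b}$. The remaining part of $g_3$ is
$$q_3+\tilde q_3+q_1\tilde q_2+q_2\tilde q_1,$$
which differs from $2\varrho^2$ by terms of valuation greater than $2$. Therefore
$$v(g_1)>1,\qquad v(g_3)>2.$$

The numbers $I_0,\dots,I_4$ are $\frac1{30},\frac1{60},\frac1{105},\frac1{168},\frac1{252}$, with valuations $-1,-2,0,-3,-2$. For $k\ge5$,
$$v(g_kI_k)\ge \tfrac k2-\log_2(k+5)>-1.$$
So the term $k=0$ in (6.2) has valuation $-1$, and every other term has larger valuation. This is a contradiction.

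**Case 2:** $v(s_0)=-1$.

Now $s_0\in\mathbb Q_2$, the degree $\nu$ of $R_n$ is odd, and the other roots $s_i$ of $R_n$ satisfy $v(s_i)>-1$. By (4.2),
$$\sum_i\frac1{s_0-s_i}=\frac{R_n''(s_0)}{2R_n'(s_0)}=-\frac{1+(6+4\varepsilon)s_0}{2s_0(1+4s_0)}.\tag{6.3}$$
Each summand has valuation $1$ and is congruent to $1/s_0$ modulo $\mathfrak b$. There is an even number of summands, so the sum lies in $\mathfrak b\cap\mathbb Q_2=4\mathbb Z_2$. The denominator on the right is a unit. Hence
$$1+(6+4\varepsilon)s_0\in4\mathbb Z_2.$$
The same holds for $\tilde\varepsilon$. Since $v(4s_0)=1$, this forces $\varepsilon=\tilde\varepsilon$.

We use the common zeros $x_0$ and $-x_0$. Put $x=x_0(1-2\xi)$ and $y=\xi^2-\xi$. Then $x^2=x_0^2(1+4y)$ and $s=s_0+x_0^2y$. Up to a nonzero constant,
$$P_mP_n=y^2(1+4y)^\varepsilon\prod_i\Big(1+\frac{x_0^2\,y}{s_0-s_i}\Big)=y^2\sum_{k\ge0}g_ky^k,$$
where the product runs over the other roots of both $R_m$ and $R_n$. We have $g_0=1$ and $v(g_k)\ge k$. Also $v(g_1)\ge2$, since both sums (6.3) lie in $4\mathbb Z_2$.

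By (6.1), $\sum_k g_k\int_0^1y^{k+2}d\xi=0$. On the other hand,
$$\int_0^1y^k\,d\xi=\frac{(-1)^k}{(2k+1)\binom{2k}k}$$
has valuation $-\sigma(k)$. So the term containing $g_0$ has valuation $-1$, and all the other terms are integral. This is again a contradiction. ∎

For Wronskians we use the following known fact in place of (6.1). Let $x_k$ be the distinct roots of $H_\lambda$, with multiplicities $m_k$. Up to an additive constant, the potential
$$\frac{x^2}4+\sum_k\frac{2m_k}{(x-x_k)^2}$$
is an iterated Darboux transform of $x^2/4$, so it has trivial monodromy [O]. By [DG, Proposition 3.3], the multiplicity of a root $x_0$ is then $r(r+1)/2$ for some $r\ge1$, and the Laurent coefficients of $(x-x_0)^{2i-1}$ vanish for $0\le i\le r$. At a multiple root we have $r\ge2$, and hence
$$m_0\ge3,\qquad\sum_{k\ne0}\frac{m_k}{(x_0-x_k)^5}=0.\tag{6.4}$$

**Theorem 6.2.** *A root of $H_\lambda$ of level $j$ has multiplicity at most $N_j(\lambda)$, and it is simple if $N_j(\lambda)\le3$. In particular, Veselov's conjecture holds for every hook, and for every $\lambda$ with $8\nmid f^\lambda$.*

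*Proof.* Let $x_0$ be a root of level $j$. Put $\alpha=x_0^4+1$, and let $D$ be the degree of $x_0^2$ over $\mathbb Q_2$. Since $v(\alpha)=2-2^{1-j}$ has denominator $2^{j-1}$, we have $D\ge2^{j-1}$.

Let $Z$ be the set of square roots of the conjugates of $x_0^2$. The polynomial $H_\lambda$ has rational coefficients and is even or odd. So the $2D$ elements of $Z$ are roots of level $j$ and multiplicity $m_0$. Theorem 4.1 gives $2Dm_0\le2^jN_j$, and hence $m_0\le N_j$.

Suppose that $N_j\le3$ and $m_0>1$. By (6.4), we must have $m_0=3$ and $D=2^{j-1}$, and $Z$ contains every root of level $j$. Also $\mathbb Q_2(\alpha)=\mathbb Q_2(x_0^2)$.

We claim that $v(x_0-x_k)<1$ for every root $x_k\ne\pm x_0$. If $x_k$ is $0$ or has another level, then $v(x_0-x_k)<\frac12$. If $x_k\in Z$, then $x_k^4+1$ is a conjugate of $\alpha$ different from $\alpha$, and Lemma 5.1 gives
$$v(x_k^4-x_0^4)\le v(\alpha)+1<3.$$
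But $v(x_k-x_0)\ge1$ would give $v(x_k^4-x_0^4)\ge3$. This proves the claim.

In (6.4), the term with $x_k=-x_0$ is $3/(2x_0)^5$, which has valuation $-5$. By the claim, every other term has larger valuation. This is a contradiction. The last assertion follows from Lemma 2.2. ∎

**Corollary 6.3.** *Let $a=k+\frac12$, where $k\ge0$ is an integer. If $m\ne n$, the Laguerre polynomials $L_m^{(a)}$ and $L_n^{(a)}$ have no common zero.*

*Proof.* Let $\lambda$ have the $\beta$-numbers $1,3,\dots,2k-1$, $2(m+k)+1$ and $2(n+k)+1$. One member of its quotient is empty, and the other has at most two rows. So $N_j(\lambda)\le3$ for $j\ge1$, by Lemma 2.2.

The polynomial $He_{2i+1}(x)$ is a multiple of $xL_i^{(1/2)}(x^2/2)$, and $(L_i^{(a)})'=-L_{i-1}^{(a+1)}$. Therefore, up to a constant and a power of $x$, the polynomial $H_\lambda(x)$ is the Wronskian of $L_m^{(a)}$ and $L_n^{(a)}$ evaluated at $x^2/2$. These Laguerre polynomials do not vanish at $0$. A common zero would thus give a multiple nonzero root of $H_\lambda$, contrary to Theorem 6.2. ∎

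**Example 1.** The table illustrates Theorem 4.1.

| $\lambda$ | $(N_0,N_1,N_2)$ | $H_\lambda$ | $x^4+1$ at the nonzero roots | level |
|---|---|---|---|---|
| $(3)$ | $(1,1,0)$ | $x(x^2-3)$ | $10$ | $1$ |
| $(2,2)$ | $(0,2,0)$ | $x^4+3$ | $-2$ | $1$ |
| $(4)$ | $(0,0,1)$ | $x^4-6x^2+3$ | $16\pm6\sqrt6$ | $2$ |
| $(3,1)$ | $(0,0,1)$ | $x^4-2x^2-1$ | $4\pm2\sqrt2$ | $2$ |
| $(3,2)$ | $(1,0,1)$ | $x(x^4-2x^2+3)$ | $\pm2\sqrt{-2}$ | $2$ |

**Example 2.** Corollary 6.3 does not extend to all integer parameters: both $L_1^{(5)}$ and $L_4^{(5)}$ vanish at $6$.
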